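\documentclass[11pt]{article}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathrm E}
\newcommand{\cE}{\mathcal E}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\title{Failure of the logarithmic delay for Fisher--KPP fronts\\
in weakly random media of dimension two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

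\begin{abstract}
We consider $u_t=\Delta u+a(x)f(u)$ on $\R^d$ or $\Z^d$, where $f$ is of
Fisher--KPP type and the initial datum has bounded support. The known
asymptotics in homogeneous and periodic media give the time needed to reach
distance $r$ as $r/w+\kappa\log r+O(1)$. We show that arbitrarily weak disorder
destroys this law in dimensions two and three. In isotropic Poissonian media of
small contrast, the delay with respect to $r/w$ almost surely exceeds every
multiple of $\log r$ at arbitrarily large distances. In the plane it exceeds a
multiple of $r^{1/6}$. On $\Z^2$, every small i.i.d.\ perturbation of a periodic
medium has a superlogarithmic delay in every direction. On $\Z^3$, there are
arbitrarily small such perturbations whose delay exceeds any prescribed multiple
of $\log r$. These results follow from a strict inequality between the quenched
Lyapunov norm of the linearized equation and its annealed norms of all positive
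orders. To prove it, we bound the exponential moment of the intersection of two
independent paths by a fractional moment of the crossing weight.
\end{abstract}

\section{Introduction and main results}\label{sec:introduction}

Let $d\in\{2,3\}$, and let a Fisher--KPP front spread from an initial datum
with bounded support. This paper asks whether the logarithmic delay of the
front persists when a homogeneous or periodic medium is made slightly random.
We show that it does not. The main case is $d=3$, where the effect of weak
disorder is marginal.

The equation goes back to Fisher \cite{Fisher} and to Kolmogorov, Petrovskii and
Piskunov \cite{KPP}, and its spreading speed in $\R^d$ was found by Aronson and
Weinberger \cite{AW}. Bramson \cite{Bramson} proved the logarithmic delay on
the line. G\"artner \cite{Gartner} obtained it in $\R^d$, and Roquejoffre, Rossi
and Roussier-Michon \cite{RRR} proved convergence of the remaining shift.
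Roquejoffre and Zhang \cite{RZ} treated anisotropic nonlocal diffusion.

For periodic media the speed is given by the formula of Freidlin and G\"artner
\cite{FG}. The logarithmic delay was established by Hamel, Nolen, Roquejoffre and
Ryzhik \cite{HNRR} on $\R$ and by Shabani \cite{Shabani} on $\R^d$. Homogeneous
lattices were studied in \cite{BFRZ,Hu}. On periodic lattices, Hu and Wang
\cite{HW} proved that the delay in each direction is at least an explicit multiple
of the logarithm. They showed that this bound is sharp along an axis on which the
growth rate does not depend, and they conjectured that it is always sharp
\cite[Conjecture~7.1]{HW}. In all these results, the time needed to travel a
distance $r$ in direction $e$ takes the form
\begin{equation}\label{eq:log-law}
 \frac r{w(e)}+\frac{d+2}{2\lambda_e}\log r+O(1).
\end{equation}
Here $w(e)$ is the spreading speed and $\lambda_e$ is the temporal growth rate of
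the leading edge.

In one-dimensional random media the front must cross every part of the medium,
and its position has fluctuations of order $\sqrt t$; see \v Cern\'y and Drewitz
\cite{CD} and Drewitz and Schmitz \cite{DS}. For $d\geq2$ the front can avoid
unfavorable regions. The leading order is then described by homogenization theory
\cite{LS}. We know of no earlier result that decides whether the next term is
logarithmic when $d=2$ or $d=3$.

The linearized equation describes a random path in a random potential. Its
Lyapunov norms were introduced by Sznitman \cite{Sznitman} and Zerner
\cite{Zerner}. For discrete-time walks, the quenched and annealed norms agree at
weak disorder when $d\geq4$ \cite{Flury,Zygouras09}, and they differ when
$d\leq3$ \cite{Zygouras13}. The latter result builds on the work of Lacoin
\cite{Lacoin} on directed polymers. A gap between these two norms does not by
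itself exclude a logarithmic correction: polymers on trees at low temperature have
both \cite{HuShi}. In the plane, polynomial lower bounds on fluctuations were
obtained by Newman and Piza \cite{NP} for first-passage percolation and by
W\"uthrich \cite{Wuthrich} for Poissonian potentials. Auffinger, Damron and Hanson
\cite{ADH} related such fluctuations to the convergence rate of the mean. For
first-passage percolation with $d\geq3$, Nakajima \cite{Nakajima} proved that the
correction to the mean diverges, with a lower bound of order
$(\log\log r)^{1/d}$. To exclude \eqref{eq:log-law} by a bound of this type, one
has to go beyond $\log r$.

Let $\mathcal X$ be $\R^d$ or $\Z^d$, and let $\Delta$ be the usual or the
nearest-neighbor Laplacian. Integrals over subsets of $\Z^d$ denote sums. Consider
\begin{equation}\label{eq:main}
 u_t=\Delta u+a(x)f(u)\quad\text{for }t>0,\ x\in\mathcal X,\qquad u(0,\cdot)=u_0.
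\end{equation}
The datum $u_0:\mathcal X\to[0,1]$ is measurable, has bounded support, and has
positive integral. We assume
\begin{equation}\label{eq:kpp}
\begin{gathered}
 f\in C^2([0,1]),\quad f(0)=f(1)=0,\quad f'(0)=1,\quad f'(1)<0,\\
 0<f(s)\leq s\quad\text{for }0<s<1.
\end{gathered}
\end{equation}
The growth rate satisfies $0<a_-\leq a\leq a_+$ for two constants $a_\pm$. It is
built from a random element $\omega$ in one of the following ways.
\begin{enumerate}
\item[(P)] $\mathcal X=\R^d$, $\omega$ is a Poisson point process of constant
intensity, and $a(x)=\mathsf a(\omega-x)$. The measurable function $\mathsf a$
takes values in $[a_-,a_+]$, depends only on the points in the unit ball, and is
invariant under rotations. It is either nondecreasing or nonincreasing under
addition of points, and it is not almost surely constant. We put $\Gamma=\R^d$.
\item[(L)] $\mathcal X=\Z^d$ and $a(x)=\bar a(x)+\omega(x)$. The function
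$\bar a>0$ is periodic with respect to $\Gamma=L_1\Z\times\cdots\times L_d\Z$.
The variables $\omega(x)$ are i.i.d., bounded, and not almost surely constant.
\end{enumerate}
An example of (P) is the two-phase medium that takes one value on the union of
the unit balls around the Poisson points and another value elsewhere. In (P),
solutions are understood in the mild sense. We write $\PP$ and $\EE$ for the law
of $\omega$ and its expectation, and $[x]$ for a point of $\Gamma$ nearest to
$x\in\R^d$. The disorder is called \emph{weak} if
\begin{equation}\label{eq:weak}
 a_+<\tfrac43a_-\quad\text{in (P)},\qquad
 \|\omega\|_\infty\leq\varepsilon_0\quad\text{in (L)},
\end{equation}
where $\varepsilon_0>0$ depends only on $\bar a$ and is given by
Lemma~\ref{lem:ballistic}. For $\theta\in(0,1)$, define the arrival time
\[
 T_\theta(x)=\inf\{t\geq0:u(t,x)\geq\theta\}.
\]
Under \eqref{eq:weak}, Proposition~\ref{prop:speed} gives a deterministic speed
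$w(e)>0$ for each $e\in\mathbb S^{d-1}$, such that the delay
\begin{equation}\label{eq:delay}
 \mathcal D_{\theta,e}(r)=T_\theta([re])-\frac r{w(e)}
\end{equation}
is almost surely $o(r)$ as $r\to\infty$.

\begin{theorem}\label{thm:poisson}
Assume \textup{(P)}, \eqref{eq:kpp} and \eqref{eq:weak}. Fix
$e\in\mathbb S^{d-1}$ and $\theta\in(0,1)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $d=2$ or $d=3$, then almost surely
\begin{equation}\label{eq:superlog}
 \limsup_{r\to\infty}\frac{\mathcal D_{\theta,e}(r)}{\log r}=+\infty.
\end{equation}
\item If $d=2$, then almost surely
$\limsup_{r\to\infty}r^{-1/6}\mathcal D_{\theta,e}(r)>0$.
\end{enumerate}
\end{theorem}

In particular, almost surely there is no constant $C$ such that
$u(t,re)\geq\theta$ for all large $t$ and all $0\leq r\leq w(e)t-C\log t$. In
periodic media on $\R^d$, such a constant exists by \cite[Theorem~1.3]{Shabani}.

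The next theorem concerns random perturbations of the periodic lattice equation
in \cite{HW}.

\begin{theorem}\label{thm:lattice}
Assume \textup{(L)} and \eqref{eq:kpp}, and fix $\theta\in(0,1)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $d=2$ and \eqref{eq:weak} holds, then \eqref{eq:superlog} holds almost
surely for each $e\in\mathbb S^1$.
\item Let $d=3$. Fix a bounded nonconstant i.i.d.\ field $\omega^0$, a direction
$e_0\in\mathbb S^2$ and a number $L>0$. There are constants $m_\varepsilon\to0$
and directions $e_\varepsilon\to e_0$ as $\varepsilon\downarrow0$ such that, for
all small $\varepsilon$, the medium $\omega=m_\varepsilon+\varepsilon\omega^0$
satisfies
\[
 \limsup_{r\to\infty}\frac{\mathcal D_{\theta,e_\varepsilon}(r)}{\log r}\geq L
 \quad\text{almost surely}.
\]
\end{enumerate}
\end{theorem}

Both theorems are deduced from a result on the linearized equation. In (P), let
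$X$ be the Brownian motion generated by $\Delta$, and put $\phi=1$, $b=a$ and
$b_+=a_+$. In (L), let $H(p)$ and $\phi_p>0$ be the periodic principal eigenpair
defined by
\[
 (\Delta+\bar a)(\ee^{-p\cdot x}\phi_p)=H(p)\ee^{-p\cdot x}\phi_p .
\]
Put $\phi=\phi_0$, $b=H(0)+\omega$ and $b_+=\operatorname{ess\,sup}b(0)$. Let $X$
jump from $x$ to each neighbor $y$ at rate $\phi(y)/\phi(x)$. Writing $\E_x$ for
the expectation when $X_0=x$, we have in both cases
\begin{equation}\label{eq:FK}
 \ee^{t(\Delta+a)}g(x)=\phi(x)\,
 \E_x\Bigl[\ee^{\int_0^tb(X_s)\,\dd s}\,(g/\phi)(X_t)\Bigr].
\end{equation}
Let $B(y)$ be the closed unit ball around $y$ in (P), and let $B(y)=\{y\}$ in (L).
Denote its hitting time by $\tau_y$. For $\lambda>b_+$, define the potential $V$
and the crossing weight $G_\lambda$ by
\[
 V=\lambda-b,\qquad \cE(t)=\ee^{-\int_0^tV(X_s)\,\dd s},\qquad
 G_\lambda(x,y)=\E_x[\cE(\tau_y)],
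\]
with $\cE(\infty)=0$. The quenched norm and the annealed norm of order $\gamma>0$
are
\begin{equation}\label{eq:norms}
\begin{split}
 \alpha_\lambda(x)&=-\lim_{r\to\infty}\frac1r\log G_\lambda(0,[rx]),\\
 \beta_{\lambda,\gamma}(x)&=-\lim_{r\to\infty}\frac1{\gamma r}
       \log\EE\bigl[G_\lambda(0,[rx])^\gamma\bigr].
\end{split}
\end{equation}
By Lemma~\ref{lem:basic}, these limits exist,
$\beta_{\lambda,\gamma}\leq\alpha_\lambda$, and $\beta_{\lambda,\gamma}$ is
nonincreasing in $\gamma$. As in \cite{NP}, we call a norm \emph{curved at $e$} if
its unit ball lies in a closed Euclidean ball and touches the boundary of that ball
at a point of the ray $\{re:r>0\}$.

\begin{theorem}\label{thm:strict}
Assume \textup{(P)} or \textup{(L)}. Let $\lambda>b_+$, $\gamma>0$ and
$e\in\mathbb S^{d-1}$. Suppose that $d=2$, or that $d=3$ and
$\beta_{\lambda,\gamma}$ is curved at $e$. Then
\[
 \beta_{\lambda,\gamma}(e)<\alpha_\lambda(e).
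\]
\end{theorem}

In (P) the norms are Euclidean up to a factor, so the curvature hypothesis holds.
The case $\gamma=1$ corresponds to \cite{Lacoin,Zygouras13}. Those proofs start
from the first moment of the weight, which is an average over paths. The delay
requires the inequality for arbitrarily small $\gamma$, where no such
representation is available.

We argue as follows. If the two norms agreed, typical paths would move by
$O(\sqrt{m\log m})$ in the transverse directions over a distance $m$ when $d=3$.
Since $\sum_m(m\log m)^{-1}$ diverges, the intersection of two independent paths of
this kind has exponentially large exponential moments, whatever their common law.
On the other hand, by improving the medium along an independent copy of the path,
we bound one of these moments by a moment of order $\gamma$ of the normalized
weight. That moment stays bounded when the norms agree.

Section~\ref{sec:prelim} constructs the norms and identifies the speed.
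Section~\ref{sec:planting} proves the intersection inequality, and
Section~\ref{sec:strict} proves Theorem~\ref{thm:strict}.
Section~\ref{sec:delay} deduces Theorems~\ref{thm:poisson} and~\ref{thm:lattice}
and lists what remains open.

\section{Crossing weights and the spreading speed}\label{sec:prelim}

This section adapts standard arguments from \cite[Chapter~5]{Sznitman} and
\cite{Zerner} to our two models. When $\lambda>b_+$ is fixed, we omit it from the
notation. There is then $\delta>0$ such that $\delta\leq V\leq\delta^{-1}$. The
constants $c,C>0$ are deterministic and may change from line to line. We use the
Harris inequality: two bounded functions of $\omega$ that are both nondecreasing,
or both nonincreasing, are nonnegatively correlated. For Poisson processes, see
\cite[Theorem~20.4]{LP}. All the weights $G(x,y)$ are monotone in $\omega$ in the
same sense.

\begin{lemma}\label{lem:basic}
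Fix $\lambda>b_+$, and let $\eta_r=\inf\{t\geq0:|X_t-X_0|\geq r\}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is $c_0>0$ such that
\begin{equation}\label{eq:exit}
 \E_x[\cE(\eta_r)]\leq C\ee^{-c_0r}\quad\text{for }x\in\mathcal X,\ r\geq0.
\end{equation}
\item For a suitable $C_0$, the function $D=C_0-\log G$ satisfies
\begin{equation}\label{eq:metric}
\begin{gathered}
 D(x,z)\leq D(x,y)+D(y,z),\qquad |D(x,y)-D(y,x)|\leq C,\\
 c|x-y|-C\leq D(x,y)\leq C(1+|x-y|).
\end{gathered}
\end{equation}
In particular, moving $x$ or $y$ by a distance $\ell$ changes $D(x,y)$ by at most
$C(1+\ell)$.
\item The limits \eqref{eq:norms} exist and define deterministic norms
$\beta_\gamma\leq\alpha$, with $\beta_\gamma$ nonincreasing in $\gamma$. Almost
surely $D(0,x)=\alpha(x)+o(|x|)$ as $|x|\to\infty$, and
\begin{equation}\label{eq:moment}
 \EE\bigl[G(x,y)^\gamma\bigr]\leq C_\gamma\ee^{-\gamma\beta_\gamma(y-x)}
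 \quad\text{for }x,y\in\mathcal X.
\end{equation}
\item Changing $\omega$ in a bounded set changes $D(0,y)$ by an amount that is
bounded uniformly in $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i) it is enough to bound $\E_x[\ee^{-\delta\eta_r}]$. This is classical for
Brownian motion. The walk has bounded rates and needs at least $r$ jumps.

In (P), $G(\cdot,y)$ is a positive weak solution of $\Delta g=Vg$ outside $B(y)$,
and it is bounded below within distance $5$ of $y$. By Harnack's inequality,
$G(x',y)$ and $G(x,y)$ are therefore comparable for $x'\in B(x)$. In (L) this is
trivial. The strong Markov property at $\tau_y$ gives $G(x,z)\geq cG(x,y)G(y,z)$,
which is the triangle inequality. The upper bound on $D$ follows by using a chain
of neighboring points, and the lower bound follows from (i). Moreover, $G(x,y)$ is
comparable to
\[
 \int_{B(x)}\E_{x'}\Bigl[\int_0^\infty\cE(t)\1_{B(y)}(X_t)\,\dd t\Bigr]
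 \phi(x')^2\,\dd x'.
\]
This expression is symmetric in $x$ and $y$, since $X$ is reversible for the
measure $\phi^2\,\dd x$. This proves (ii).

For $x\in\Gamma$, Kingman's theorem gives a deterministic almost sure limit of
$D(0,kx)/k$. By \eqref{eq:metric}, the limit extends to a norm on $\R^d$, and the
convergence is uniform in the direction. By the triangle and Harris inequalities,
$x\mapsto-\log\EE[\ee^{-\gamma D(0,x)}]$ is subadditive on $\Gamma$. Fekete's lemma
and \eqref{eq:metric} give the norm $\beta_\gamma$ and the bound
\eqref{eq:moment}. The comparisons between the norms follow from Jensen's
inequality.

Finally, let primes refer to the modified medium. By the Markov property,
\[
 G'(0,y)-G(0,y)=\E_0\int_0^{\tau_y}\cE'(t)(V-V')(X_t)\,G(X_t,y)\,\dd t.
\]
On the bounded support of $V-V'$ we have $G(\cdot,y)\leq CG(0,y)$ by (ii). Hence
$G'(0,y)\leq CG(0,y)$. Exchanging the two media proves (iv).
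\end{proof}

In (L), let $\bar\alpha_\lambda$ be the norm obtained for $\omega=0$, where
$\lambda>H(0)$. We use the following facts from \cite[Lemma~2.5]{HW}. The function
$H$ is even, analytic and superlinear, and its Hessian is positive definite. When
the law of $X$ is tilted by the martingale
\[
 \ee^{-p\cdot X_t-(H(p)-H(0))t}(\phi_p/\phi_0)(X_t),
\]
the walk has velocity $-\nabla H(p)$ and variance $O(t)$. If $\omega=0$ and
$H(p)=\lambda$, optional stopping gives $G_\lambda(x,0)\leq C\ee^{-p\cdot x}$. If in
addition $\nabla H(p)$ is a positive multiple of $x$, the tilted walk from $[rx]$
comes within distance $o(r)$ of zero with probability tending to one. The bound is
then sharp at the exponential scale, and so
\begin{equation}\label{eq:periodic-norm}
 \bar\alpha_\lambda(x)=\max\{p\cdot x:H(p)\leq\lambda\}.
\end{equation}
Thus $\bar\alpha_\lambda(x)$ is smooth in $(\lambda,x)$ for $x\neq0$, and its unit
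sphere has positive principal curvatures. For $\|\omega\|_\infty\leq\varepsilon$,
monotonicity in $V$ gives
\begin{equation}\label{eq:sandwich}
 \bar\alpha_{\lambda-\varepsilon}\leq\beta_{\lambda,\gamma}
 \leq\alpha_\lambda\leq\bar\alpha_{\lambda+\varepsilon},
\end{equation}
where the first inequality requires $\lambda>H(0)+\varepsilon$.

\begin{lemma}\label{lem:ballistic}
There is $\varepsilon_0>0$ such that, under \eqref{eq:weak}, the maximum
\begin{equation}\label{eq:speed}
 \frac1{w(e)}=\max_{\lambda>b_+}\frac{\alpha_\lambda(e)}\lambda
\end{equation}
is attained at some $\lambda_e>b_+$ for every $e\in\mathbb S^{d-1}$.
\end{lemma}
\begin{proof}
By H\"older's inequality, $\lambda\mapsto\alpha_\lambda(e)$ is concave, and hence
continuous. In (P), comparison with constant potentials gives
$\sqrt{\lambda-a_+}\leq\alpha_\lambda(e)\leq\sqrt{\lambda-a_-}$. The quotient in
\eqref{eq:speed} therefore tends to zero at infinity, and it is at least
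$1/(2\sqrt{a_+})$ at $\lambda=2a_+$. Its upper limit as $\lambda\downarrow a_+$ is
at most $\sqrt{a_+-a_-}/a_+$. This is less than $1/(2\sqrt{a_+})$ by
\eqref{eq:weak}.

In (L), \eqref{eq:periodic-norm} shows that $\bar\alpha_\lambda(e)/\lambda$ tends
to zero, uniformly in $e$, as $\lambda\downarrow H(0)>0$ and as
$\lambda\to\infty$. It has a positive minimum over $e$ at $\lambda=H(0)+1$. The
assertion follows from \eqref{eq:sandwich} when $\varepsilon_0$ is small.
\end{proof}

Assumption \eqref{eq:weak} is used only through this lemma.

\begin{proposition}\label{prop:speed}
Suppose that the maximum in \eqref{eq:speed} is attained at $\lambda_e>b_+$. Then
$T_\theta([re])/r\to1/w(e)$ almost surely. With $D$ and $\alpha$ taken at
$\lambda=\lambda_e$, one has
\begin{equation}\label{eq:delay-lower}
 \lambda_e\mathcal D_{\theta,e}(r)\geq D(0,[re])-r\alpha(e)-C_\theta
 \quad\text{for }r\geq0.
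\end{equation}
\end{proposition}
\begin{proof}
By \eqref{eq:kpp}, \eqref{eq:FK} and \eqref{eq:metric},
\[
 u(t,x)\leq C\ee^{\lambda_et}\,\E_x[\cE(t);X_t\in\supp u_0]
 \leq C\ee^{\lambda_et-D(0,x)}.
\]
This gives \eqref{eq:delay-lower}, and hence
$\liminf T_\theta([re])/r\geq s_*:=1/w(e)$.

For the converse, fix $s>s_*$. For a large integer $m$ put $x_k=[kme]$. We claim
that there is $c>0$ such that
\begin{equation}\label{eq:block}
 \ee^{sm(\Delta+a)}\1_{B(x_k)}\geq\ee^{cm}\quad\text{on }B(x_{k+1})
\end{equation}
with probability tending to one as $m\to\infty$, uniformly in $k$.

The concave function $A(\lambda)=\alpha_\lambda(e)$ satisfies
$A(\lambda)\leq s_*\lambda$, with equality at $\lambda_e$. Given a small
$\varepsilon>0$, choose points of differentiability
$\lambda_1<\lambda_e<\lambda_2$ within distance $\varepsilon$ of $\lambda_e$. The
slopes $s_i=A'(\lambda_i)$ satisfy $s_2\leq s_*\leq s_1\leq C$. Let $y\in\Gamma$ and
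$x-y=re+O(1)$. Apply the exponential Chebyshev inequality with parameters slightly
above and below $\lambda_i$. It shows that the paths with
$|\tau_y-s_ir|>\varepsilon r$ carry a fraction of $G_{\lambda_i}(x,y)$ that tends to
zero in probability. By \eqref{eq:metric}, this holds simultaneously for all such
$x$. Hence, with probability tending to one,
\[
 \E_x\Bigl[\ee^{\int_0^{\tau_y}b(X_t)\,\dd t};\ \tau_y\leq(s_i+\varepsilon)r\Bigr]
 \geq\ee^{r(\lambda_is_i-A(\lambda_i)-C\varepsilon)}
 \geq\ee^{r(\lambda_e(s_i-s_*)-C\varepsilon)}.
\]
Write $m=r_1+r_2$ with $r_i\geq0$ and $r_1s_1+r_2s_2=ms_*$, and concatenate two
such pieces. The paths from $B(x_{k+1})$ that reach $B(x_k)$ in this way by time
$(s_*+\varepsilon)m$ have weight at least $\ee^{-C\varepsilon m}$. The remaining
time $t'\geq(s-s_*-\varepsilon)m$ contributes at least $c\,\ee^{a_-t'}(t')^{-d/2}$.
This proves \eqref{eq:block} when $\varepsilon$ is small.

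For a large constant $C$, the paths that leave the ball of radius $Cm$ around
$x_k$ contribute at most one to \eqref{eq:block}. Decrease $c$, and call $k$ good if
\eqref{eq:block} holds with these paths discarded. These events have a finite range
of dependence. By the law of large numbers, the upper density of the bad indices is
almost surely as small as we wish, provided that $m$ is large. Since $a\geq a_-$,
\eqref{eq:block} holds for every $k$ and all large $m$ if $s$ is replaced by a
sufficiently large constant $s_0>s$.

Put $\kappa=c/s_0$. If $\epsilon>0$ is small, depending on $m$, then
$\epsilon\,\ee^{-\kappa t}\ee^{t(\Delta+a)}\1_{B(x_k)}$ is a subsolution of
\eqref{eq:main} for $0\leq t\leq s_0m$, because $f'(0)=1$. We may also assume that
$u(1,\cdot)\geq\epsilon$ on $B(0)$. The bound $u\geq\epsilon$ therefore passes from
$B(x_k)$ to $B(x_{k+1})$ in time $sm$ if $k$ is good, and in time $s_0m$ otherwise.
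Finally, the solution of $v_t=\Delta v+a_-f(v)$ with datum $\epsilon\1_{B(0)}$ tends
to one locally uniformly; see \cite{AW} and \cite[Lemma~4.9]{HW}. Thus $u$ reaches
$\theta$ at every point within distance $2m$ of $x_k$ after a further time that does
not depend on $k$. Letting $r\to\infty$, then $m\to\infty$, and then
$s\downarrow s_*$ gives $\limsup T_\theta([re])/r\leq s_*$.
\end{proof}

\section{An intersection inequality}\label{sec:planting}

In this section we fix $\lambda>b_+$, $e\in\mathbb S^{d-1}$, and $p\in\R^d$ with
$p\cdot e=\alpha(e)$. Put $n=p/|p|$. For an integer $K\geq4$, to be chosen in
Lemma~\ref{lem:useful}, define
\[
 \sigma_k=\inf\{t\geq0:n\cdot X_t\geq10Kk\},\qquad Y_k=X_{\sigma_k},\qquad
 h=10K|p|.
\]
For $z\in\Z^d$ let $Q_z=Kz+[0,K)^d$, and define $z_k$ by $Y_k\in Q_{z_k}$. If
$X_0=0$, then $10Kk\leq n\cdot Y_k\leq10Kk+1$, so that
\begin{equation}\label{eq:slab}
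 z_0=0,\qquad |n\cdot z_k-10k|\leq2.
\end{equation}
In particular, the $z_k$ are distinct.

Choose $x_N=[r_Ne]$ such that $n\cdot x_N=10KN+O(1)$ and
$B(x_N)\subset\{n\cdot x\geq10KN\}$. Put
\[
 Z_N=\ee^{hN}G(0,x_N).
\]
By Lemma~\ref{lem:basic}, $\log Z_N=o(N)$ almost surely. Let $\mu_N$ be the law of
the process started at zero and weighted by $\cE(\tau_{x_N})/G(0,x_N)$. Since
$\sigma_N\leq\tau_{x_N}$, every nonnegative function $\Psi$ of $(Y_0,\ldots,Y_N)$
satisfies
\begin{equation}\label{eq:path-bound}
 \mu_N[\Psi]\leq Z_N^{-1}\ee^{hN}\E_0[\cE(\sigma_N)\Psi].
\end{equation}
We say that a property holds \emph{typically} if its $\mu_N$-probability tends to
one in $\PP$-probability as $N\to\infty$.

We next define an improved medium $\omega^+$. Let $\omega'$ be an independent copy
of $\omega$, and include it in $\PP$. In (L), put $\omega^+=\max\{\omega,\omega'\}$.
In (P), put $\omega^+=\omega\cup\omega'$ if $\mathsf a$ is nondecreasing, and
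$\omega^+=\varnothing$ if it is nonincreasing. The associated growth rate satisfies
$a^+\geq\max\{a,a'\}$. Since the medium is nonconstant,
$\EE[a^+(x)-a(x)]$ is a positive constant.

Write $\omega_z$ and $\omega_z^+$ for the restrictions to $Q_z$. The pairs
$(\omega_z,\omega_z^+)$ are i.i.d.\ up to translation. The law of $\omega_z^+$ has a
density $\rho$ with respect to that of $\omega_z$, and
\begin{equation}\label{eq:chi-square}
 \mathsf v:=\EE\bigl[(\rho(\omega_z)-1)^2\bigr]<\infty.
\end{equation}
Indeed, $\rho$ is bounded in the first and third cases. In the second, it is a
constant multiple of $2^j$, where $j$ is the number of points in $Q_z$.

Let $Q_z^-$ be the set of points of $Q_z$ at distance greater than one from its
complement. Call $z$ \emph{useful} if $\int_{Q_z^-}(a^+-a)\geq1$. This depends only
on $(\omega_z,\omega_z^+)$. The set of useful cubes met by a path is
\[
 \Pi=\{z_k:0\leq k<N,\ z_k\text{ is useful}\}.
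\]

\begin{lemma}\label{lem:useful}
There are $K$ and $C_1$ such that, typically,
\begin{equation}\label{eq:length}
 \sum_{k=0}^{N-1}|z_{k+1}-z_k|\leq C_1N
\end{equation}
and $|\Pi|\geq N/2$.
\end{lemma}
\begin{proof}
By \eqref{eq:exit},
$\E_y[\cE(\sigma_{k+1})\ee^{c_0|Y_{k+1}-y|/2}]\leq C$, with $C$ independent of $K$.
The strong Markov property and \eqref{eq:path-bound} give
\[
 \mu_N\Bigl[\exp\Bigl(\frac{c_0}2\sum_{k<N}|Y_{k+1}-Y_k|\Bigr)\Bigr]
 \leq Z_N^{-1}\ee^{hN}C^N.
\]
Since $h=10K|p|$, Markov's inequality yields \eqref{eq:length} with $C_1$
independent of $K$.

There are at most $\ee^{C_1N}(\sum_z\ee^{-|z|})^N=:C_2^N$ sequences that start at
zero and satisfy \eqref{eq:length}. Let $q_K$ be the probability that a cube is not
useful. For a fixed sequence of distinct cubes, the probability that fewer than
$N/2$ of the first $N$ are useful is at most $2^Nq_K^{N/2}$. By the law of large
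numbers, $q_K\to0$ as $K\to\infty$. It remains to choose $K$ such that
$2C_2\sqrt{q_K}<1$.
\end{proof}

We fix this $K$, and allow later constants to depend on it. For a finite set
$S\subset\Z^d$, let $\omega^S$ agree with $\omega^+$ on the cubes indexed by $S$ and
with $\omega$ elsewhere. The corresponding potential satisfies $V^S\leq V$.

\begin{lemma}\label{lem:gain}
There is $c_1>0$ such that, for all $N$ and $S$,
\begin{equation}\label{eq:gain}
 Z_N(\omega^S)\geq Z_N(\omega)\,\mu_N\bigl[(1+c_1)^{|S\cap\Pi|}\bigr].
\end{equation}
\end{lemma}
\begin{proof}
Let $y\in Q_z$ be a possible value of $Y_k$, where $z\in S$ is useful. Let $\eta$ be
the exit time from the ball of radius $4K$ around $y$. For a path started at $y$, we
have $\eta\leq\sigma_{k+1}$. For bounded $\varphi\geq0$, put
$g(x)=\E_x[\cE(\eta)\varphi(X_\eta)]$, and define $g^S$ in the same way with $V^S$.
The inequality $\ee^s\geq1+s$ and the Markov property give
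\[
 g^S(y)\geq g(y)+\E_y\int_0^\eta\cE(t)(V-V^S)(X_t)\,g(X_t)\,\dd t.
\]
The cube $Q_z$ lies within distance $2K$ of $y$. On this cube $g\geq cg(y)$. In (P)
this is Harnack's inequality, and in (L) it follows by forcing the walk to visit $y$
before $\eta$. Since $V\leq\delta^{-1}$, the weighted occupation measure
$\E_y\int_0^\eta\cE(t)\1_{\{X_t\in\cdot\}}\,\dd t$ has density at least $c$ on
$Q_z$. Finally, $V-V^S=a^+-a$ on $Q_z^-$. Hence $g^S(y)\geq(1+c_1)g(y)$.

Let $P_k(y,\dd y')=\E_y[\cE(\sigma_{k+1});Y_{k+1}\in\dd y']$. The strong Markov
property at $\eta$ shows that $P_k^S(y,\cdot)\geq(1+c_1)P_k(y,\cdot)$ for the points
$y$ just considered. For all other $y$ we have $P_k^S(y,\cdot)\geq P_k(y,\cdot)$,
and also $G^S\geq G$. Inserting these inequalities into
\[
 G(0,x_N)=\int P_0(0,\dd y_1)\cdots P_{N-1}(y_{N-1},\dd y_N)\,G(y_N,x_N)
\]
proves \eqref{eq:gain}.
\end{proof}

Let $\mathsf P$ be a probability measure on finite subsets of $\Z^d$, with
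expectation $\mathsf E$. For $\xi\geq0$, define
\begin{equation}\label{eq:overlap}
 \mathcal O_{\mathsf P}(\xi)=\mathsf E^{\otimes2}\bigl[(1+\xi)^{|\Pi\cap\Pi'|}\bigr]
 =\sum_{A\subset\Z^d}\xi^{|A|}\,\mathsf P(A\subset\Pi)^2,
\end{equation}
where $\Pi$ and $\Pi'$ are independent with law $\mathsf P$ and the sum is over
finite sets. This quantity is the second moment of the likelihood ratio for a random
path planted in noise; see \cite{ACHZ}. If the planted path is an independent copy
of the path chosen by the medium, the same quantity also bounds the gain in
\eqref{eq:gain} from below. The gain involves the first power of the planting
probability, whereas the likelihood ratio involves its square.

\begin{proposition}\label{prop:intersection}
For each $\gamma\in(0,1]$ there is $\xi>0$ with the following property. Let
$N\geq1$ and $\varepsilon>0$, and let $\mathcal R$ be a family of finite subsets of
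$\Z^d$. Suppose that the event
\[
 \mathcal G=\{Z_N\geq\ee^{-\varepsilon N}\}\cap\{\mu_N(\Pi\in\mathcal R)\geq1/2\}
\]
has probability at least $1/2$. Then there is a probability measure $\mathsf P$ on
$\mathcal R$ such that
\begin{equation}\label{eq:intersection}
 \mathcal O_{\mathsf P}(\xi)\leq16\,\ee^{\varepsilon N}\,\EE[Z_N^\gamma].
\end{equation}
\end{proposition}
\begin{proof}
Sample $(\omega,\omega^+)$ conditionally on $\mathcal G$, and then sample a path
from $\mu_N(\,\cdot\mid\Pi\in\mathcal R)$. Let $\mathsf P$ be the resulting law of
$\Pi$. Since $|\Pi|\leq N$, the function $\mathcal O_{\mathsf P}$ is finite. Put
$s=\gamma/2$ and $1+c_2=(1+c_1)^s$. By \eqref{eq:gain} and the concavity of
$x\mapsto x^s$, every deterministic $S$ satisfies
\begin{equation}\label{eq:fixed-set}
 \EE[Z_N(\omega^S)^s]\geq\tfrac14\ee^{-\varepsilon N/2}\,
 \mathsf E\bigl[(1+c_2)^{|S\cap\Pi|}\bigr].
\end{equation}

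Choose $t\in(0,1]$ with $t\mathsf v\leq c_2$, and put $\xi=tc_2$. Let $\Pi'$ have
law $\mathsf P$ and be independent of everything else. Form $S$ by keeping each
element of $\Pi'$ independently with probability $t$. The average of the right side
of \eqref{eq:fixed-set} over $S$ is
$\frac14\ee^{-\varepsilon N/2}\mathcal O_{\mathsf P}(\xi)$. The average of the left
side is $\EE[Z_N^sW]$, where
\[
 W=\mathsf E\prod_{z\in\Pi'}\bigl(1+t(\rho(\omega_z)-1)\bigr).
\]
By the independence of the cubes and \eqref{eq:chi-square},
$\EE[W^2]=\mathcal O_{\mathsf P}(t^2\mathsf v)\leq\mathcal O_{\mathsf P}(\xi)$. The
Cauchy--Schwarz inequality now gives
\[
 \tfrac14\ee^{-\varepsilon N/2}\mathcal O_{\mathsf P}(\xi)
 \leq\EE[Z_N^\gamma]^{1/2}\,\mathcal O_{\mathsf P}(\xi)^{1/2},
\]
which is \eqref{eq:intersection}.
\end{proof}

\section{Strict inequality of the Lyapunov norms}\label{sec:strict}

We keep the notation of Section~\ref{sec:planting}. Write $x_\perp=x-(x\cdot e)e$,
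and put
\[
 \ell_m=m\log(m+1),\qquad \varrho_m=\ell_m^{1/(d-1)},\qquad
 R_M=\sum_{m=1}^M\frac1{\ell_m}.
\]
Then $R_M\geq1$ and $R_M\to\infty$. By the concavity of the logarithm,
\begin{equation}\label{eq:doubling}
 \ell_g/\ell_m\leq(g/m)^2\quad\text{for }g\geq m\geq1.
\end{equation}

\subsection{Transverse displacements when the norms agree}

\begin{lemma}\label{lem:transverse}
Let $\gamma\in(0,1]$, and suppose that $\Xi(x):=\beta_\gamma(x)-p\cdot x$ is
nonnegative on $\R^d$. If $d=3$, suppose also that
\begin{equation}\label{eq:curvature}
 \Xi(x)\geq c|x_\perp|^2/|x|\quad\text{for }x\neq0.
\end{equation}
There is $C_3$, independent of $m$, such that for each fixed $m\geq1$, typically,
\begin{equation}\label{eq:transverse}
 \sum_{k=0}^{N-m}|(z_{k+m}-z_k)_\perp|\leq C_3N\varrho_m.
\end{equation}
\end{lemma}
\begin{proof}
In this proof, constants do not depend on $m$ unless this is indicated. Fix
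$0\leq k_0<m$, and let $k_j=k_0+jm$ for $0\leq j\leq J$, where $J$ is the largest
index with $k_J\leq N$. For a small $\kappa\in(0,1]$, put
\[
 \widetilde Z=\ee^{hN}\E_0\Bigl[\cE(\sigma_N)
 \exp\Bigl(\kappa\sum_{j<J}\Xi(Y_{k_{j+1}}-Y_{k_j})\Bigr)\Bigr].
\]
For $y\in\Z^d$, let $U_y$ be the set of points of $\mathcal X$ in the half-open
unit cube centered at $y$. Since $d\leq3$, we have $U_y\subset B(y)$. If $U_y$ and
$U_{y'}$ contain possible values of $Y_{k_j}$ and $Y_{k_{j+1}}$, define
\[
 W_j(y,y')=\ee^{hm+\kappa\Xi(y'-y)}\sup_{x\in U_y}
 \E_x\bigl[\cE(\sigma_{k_{j+1}});\,Y_{k_{j+1}}\in U_{y'}\bigr].
\]

Let $W_j^{\mathrm{near}}(y,y')$ be the same quantity restricted to paths that stay
within distance $Am$ of $y$. By \eqref{eq:exit}, the other paths contribute at most
\[
 C\exp\bigl(hm+C\kappa|y-y'|-c_0\max\{Am,|y-y'|\}\bigr).
\]
Choose $\kappa$ with $C\kappa\leq c_0/4$ and $A\geq2$ with $c_0A\geq2h$. Then
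\[
 W_j(y,y')\leq\widehat W_j(y,y'):=W_j^{\mathrm{near}}(y,y')+C\ee^{-c_0|y-y'|/4}.
\]
Since $hm=p\cdot(y'-y)+O(1)$, $\kappa\leq1$ and $\Xi\geq0$, we have
$W_j^{\mathrm{near}}(y,y')\leq C\ee^{\beta_\gamma(y'-y)}G(y,y')$. Therefore
\eqref{eq:moment} gives
\begin{equation}\label{eq:step-moment}
 \EE\bigl[\widehat W_j(y,y')^\gamma\bigr]
 \leq C\1_{\{|y-y'|\leq2Am\}}+C\ee^{-c|y-y'|}.
\end{equation}

The variable $\widehat W_j(y,y')$ depends only on the medium in the slab
$|n\cdot x-10Kk_j|\leq Am+C$. Hence there is an integer $A'$, independent of $m$,
such that the variables with $j$ in a fixed residue class modulo $A'$ are
independent. By the strong Markov property, \eqref{eq:exit}, and the Lipschitz
continuity of $\Xi$,
\[
 \widetilde Z\leq C^{J+1}\ee^{2hm}\sum_{y_0,\ldots,y_J}\ee^{-c_0|y_0|}
 \prod_{j<J}\widehat W_j(y_j,y_{j+1}).
\]
Raise this to the power $\gamma/A'\leq1$, use subadditivity of that power, and apply
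H\"older's inequality to the $A'$ residue classes. By \eqref{eq:step-moment},
\[
 \EE\bigl[\widetilde Z^{\gamma/A'}\bigr]
 \leq C_mC^J\sum_{y_0,\ldots,y_J}\ee^{-c|y_0|}
 \prod_{j<J}\EE\bigl[\widehat W_j(y_j,y_{j+1})^\gamma\bigr]^{1/A'}
 \leq C_m(Cm^d)^{N/m}.
\]
Thus $\log\widetilde Z\leq CN\log(m+1)/m$ with probability tending to one. By
\eqref{eq:path-bound}, $\log Z_N=o(N)$ and Markov's inequality, typically
\[
 \sum_{j<J}\Xi(Y_{k_{j+1}}-Y_{k_j})\leq CN\log(m+1)/m.
\]
Summing over the $m$ values of $k_0$, we find that typically
\begin{equation}\label{eq:excess}
 \sum_{k=0}^{N-m}\Xi(Y_{k+m}-Y_k)\leq CN\log(m+1).
\end{equation}

For $x=Y_{k+m}-Y_k$ we have $c|x|\leq\beta_\gamma(x)\leq Cm+\Xi(x)$. If $d=2$, this
and \eqref{eq:excess} give $\sum_k|Y_{k+m}-Y_k|\leq CNm\leq CN\varrho_m$. If $d=3$,
then \eqref{eq:curvature} gives $|x_\perp|\leq C\sqrt{m\Xi(x)}+C\Xi(x)$. By
\eqref{eq:excess} and the Cauchy--Schwarz inequality,
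\[
 \sum_{k=0}^{N-m}|(Y_{k+m}-Y_k)_\perp|\leq CN\sqrt{m\log(m+1)}=CN\varrho_m.
\]
Since $|Y_k/K-z_k|\leq\sqrt d$, \eqref{eq:transverse} follows in both cases.
\end{proof}

\subsection{Intersections of independent paths}

For $M\geq1$, call a sequence $z_0,\ldots,z_N$ in $\Z^d$ \emph{$M$-regular} if it
satisfies \eqref{eq:slab}, \eqref{eq:length}, and \eqref{eq:transverse} for all
$m\leq M^2$. Let $\mathcal R_{N,M}$ be the family of sets that consist of at least
$N/2$ terms of an $M$-regular sequence. The next lemma requires no Markov property.
Its proof uses weighted chains of points, as do the many-body tests in \cite{BL}.

\begin{lemma}\label{lem:overlap}
There is $C_4$, independent of $M$ and $N$, with the following property. Let
$N\geq8M$ and $q=\lfloor N/(4M)\rfloor$. Every probability measure $\mathsf P$ on
$\mathcal R_{N,M}$ satisfies
\begin{equation}\label{eq:overlap-lower}
 \mathcal O_{\mathsf P}(\xi)\geq\xi\,(C_4N)^{-d}\,(\xi R_M/C_4)^q
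 \quad\text{for }\xi>0.
\end{equation}
\end{lemma}
\begin{proof}
Let $x\in\Z^d$. If there is an integer $g\geq1$ with $|n\cdot x-10g|\leq4$, then it
is unique, and we put
\[
 \mathsf k(x)=\frac{\min\{1,M/g\}}{R_M\,\ell_g^2}
 \Bigl(1+\frac{|x_\perp|}{\varrho_g}\Bigr)^{-d}.
\]
Otherwise put $\mathsf k(x)=0$. Since $n\cdot e>0$, the sum of the last factor over
the points with a given $g$ is at most $C\varrho_g^{d-1}=C\ell_g$. Hence
\[
 \sum_{x\in\Z^d}\mathsf k(x)\leq\frac C{R_M}
 \Bigl(R_M+\sum_{g>M}\frac M{g^2}\Bigr)\leq C.
\]
Consider sets $A=\{y_0,\ldots,y_q\}$ with $n\cdot y_0<\cdots<n\cdot y_q$ and
$|y_0|\leq C_1N$, and give them the weight
$\mathsf k(A)=\prod_{j=1}^q\mathsf k(y_j-y_{j-1})$. All other sets have weight zero.
The total weight is at most $(CN)^dC^q$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:chain-CS}
 \Bigl(\mathsf E\sum_{A\subset\Pi}\sqrt{\mathsf k(A)}\Bigr)^2
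 \leq(CN)^dC^q\sum_{|A|=q+1}\mathsf P(A\subset\Pi)^2.
\end{equation}
In view of \eqref{eq:overlap}, it suffices to prove that every
$\Pi\in\mathcal R_{N,M}$ satisfies
\begin{equation}\label{eq:chain-lower}
 \sum_{A\subset\Pi}\sqrt{\mathsf k(A)}\geq(R_M/C)^{q/2}.
\end{equation}

Write $\Pi=\{z_{k(1)},z_{k(2)},\ldots\}$, where $(z_k)$ is $M$-regular and
$k(1)<k(2)<\cdots$. Let $i_0$ be uniform on $\{1,\ldots,\lfloor N/4\rfloor\}$.
Independently, let $m_1,\ldots,m_q$ be i.i.d.\ with law $\nu(m)=1/(R_M\ell_m)$ on
$\{1,\ldots,M\}$. Put $i_j=i_{j-1}+m_j$, so that $i_q\leq N/2$, and put
$y_j=z_{k(i_j)}$. Denote the average over these choices by $\langle\cdot\rangle$.
Different choices give different subsets of $\Pi$. By Jensen's inequality,
\begin{equation}\label{eq:chain-Jensen}
 \sum_{A\subset\Pi}\sqrt{\mathsf k(A)}
 \geq\Bigl\langle\prod_{j=1}^q\frac{\sqrt{\mathsf k(y_j-y_{j-1})}}{\nu(m_j)}\Bigr\rangle
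 \geq\exp\Bigl(\frac12\sum_{j=1}^q
 \Bigl\langle\log\frac{\mathsf k(y_j-y_{j-1})}{\nu(m_j)^2}\Bigr\rangle\Bigr).
\end{equation}

Fix $j$, and abbreviate $i=i_{j-1}$, $m=m_j$ and $g=k(i+m)-k(i)\geq m$. Put
\[
 U_{k,g}=|(z_{k+g}-z_k)_\perp|/\varrho_g,\qquad U=U_{k(i),g}.
\]
By \eqref{eq:slab}, \eqref{eq:doubling} and $m\leq M$,
\begin{equation}\label{eq:one-step}
 \frac{\mathsf k(y_j-y_{j-1})}{\nu(m)^2}\geq R_M\,(m/g)^5(1+U)^{-d}.
\end{equation}
Each value of the pair $(i,m)$ has probability at most $8\nu(m)/N$. For fixed $m$,
we have $\sum_i(k(i+m)-k(i))\leq mN$. It follows that $\langle g/m\rangle\leq8$, and
hence $\langle\log(g/m)\rangle\leq\log8$. Since $g\geq m$, we also have
\[
 \log(1+U)\leq4\log(g/m)+(m/g)^4U.
\]
The map $(i,m)\mapsto(k(i),g)$ is injective. By \eqref{eq:doubling} and
$m\leq\min\{g,M\}$,
\[
 \nu(m)(m/g)^4\leq\frac{\min\{1,M/g\}^2}{R_M\ell_g}.
\]
For $g\leq M^2$, \eqref{eq:transverse} gives $\sum_kU_{k,g}\leq C_3N$. For every
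$g$, \eqref{eq:length} gives $\sum_kU_{k,g}\leq CNg$. Consequently,
\[
 \begin{split}
 \langle(m/g)^4U\rangle
 &\leq\frac8{NR_M}\sum_{g\geq1}\frac{\min\{1,M/g\}^2}{\ell_g}\sum_kU_{k,g}\\
 &\leq\frac C{R_M}\Bigl(R_M+\sum_{g>M}\frac{M^2}{g^3}
       +\sum_{g>M^2}\frac{M^2}{g^2}\Bigr)\leq C.
 \end{split}
\]
By \eqref{eq:one-step}, each average in the exponent of \eqref{eq:chain-Jensen} is
therefore at least $\log R_M-C$. This proves \eqref{eq:chain-lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strict}]
Suppose that $\beta_\gamma(e)=\alpha(e)$. If $d=2$, choose any $p$ such that
$p\cdot x\leq\beta_\gamma(x)$ for all $x$, with equality at $e$. If $d=3$, put
$v=e/\beta_\gamma(e)$. Let $p$ be normal at $v$ to the Euclidean ball in the
curvature hypothesis, with $p\cdot v=1$. Then $p\cdot y\leq1-c|y-v|^2$ whenever
$\beta_\gamma(y)\leq1$. Taking $y=x/\beta_\gamma(x)$ gives \eqref{eq:curvature}. In
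both cases $p\cdot e=\alpha(e)$. Decreasing $\gamma$ increases $\beta_\gamma$ and
preserves all these properties, so we may assume that $\gamma\leq1$.

Apply Section~\ref{sec:planting} with this $p$. Since
$\beta_\gamma(x_N)\geq p\cdot x_N\geq hN$, \eqref{eq:moment} gives
$\EE[Z_N^\gamma]\leq C$. Let $\xi$ be given by
Proposition~\ref{prop:intersection}. Choose $M$ such that $\xi R_M/C_4\geq\ee$, and
put $\varepsilon=1/(8M)$. By Lemmas~\ref{lem:useful} and~\ref{lem:transverse},
typically $\Pi\in\mathcal R_{N,M}$. Since $\log Z_N=o(N)$,
Proposition~\ref{prop:intersection} applies for all large $N$ with
$\mathcal R=\mathcal R_{N,M}$. Together with Lemma~\ref{lem:overlap}, it gives
\[
 \xi\,(C_4N)^{-d}\,\ee^{\lfloor N/(4M)\rfloor}\leq C\ee^{N/(8M)}.
\]
This is false for large $N$.
\end{proof}

\section{Lower bounds on the delay}\label{sec:delay}

Fix $\lambda>b_+$ and $e\in\mathbb S^{d-1}$, and put
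\[
 \mathsf d(r)=D(0,[re])-r\alpha(e).
\]
By Lemma~\ref{lem:basic}(iv) and Kolmogorov's zero--one law, the upper limits of
$\mathsf d(r)/\log r$ and $\mathsf d(r)/r^{1/6}$ are almost surely constant. By
\eqref{eq:delay-lower}, lower bounds for these constants at $\lambda=\lambda_e$ give
lower bounds on the delay.

\subsection{Favorable stretches and the logarithmic scale}

If the delay is small, then unusually favorable stretches of the medium must be
rare. Otherwise one could join them and improve on $\alpha(e)$. The idea is that of
the rare-stretch argument for pinning models \cite{GT}; compare also \cite{ADH}.

\begin{lemma}\label{lem:stretch}
Let $\psi:[0,\infty)\to[0,\infty)$ be concave and nondecreasing, and suppose that
\[
 \PP\bigl(\mathsf d(r)\leq\psi(r)\text{ for every integer }r\geq0\bigr)\geq1/2.
\]
Let $m\geq1$ be an integer and let $\Lambda>0$. If
$q=\PP(\mathsf d(m)\leq-\Lambda)$ is positive, then
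\begin{equation}\label{eq:stretch}
 \Lambda\leq\psi(4m/q)+C,
\end{equation}
where $C$ does not depend on $\psi$, $m$ or $\Lambda$.
\end{lemma}
\begin{proof}
Put $y_k=[kme]$. Let $E_k$ be the event that
\[
 \begin{gathered}
 D(y_k,y_k+[me])\leq m\alpha(e)-\Lambda,\\
 D(y_{k+1},y_{k+1}+[re])\leq r\alpha(e)+\psi(r)\quad\text{for every integer }r\geq0.
 \end{gathered}
\]
By stationarity and the Harris inequality, $\PP(E_k)\geq q/2$. Let
$k_1<\cdots<k_J$ be the indices $0\leq k<N$ for which $E_k$ occurs. Since
$\EE J\geq qN/2$ and $J\leq N$, we have $\PP(J\geq qN/4)\geq q/4$. Put $k_{J+1}=N$
and $r_j=(k_{j+1}-k_j-1)m$. On the event $J\geq qN/4$, \eqref{eq:metric} and the
concavity of $\psi$ give
\[
 \mathsf d(Nm)\leq\mathsf d(k_1m)+\sum_{j=1}^J\bigl(\psi(r_j)+C-\Lambda\bigr)
 \leq\mathsf d(k_1m)+J\bigl(\psi(4m/q)+C-\Lambda\bigr).
\]
Almost surely $\max_{k\leq N}|\mathsf d(km)|=o(N)$. Letting $N\to\infty$ proves
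\eqref{eq:stretch}.
\end{proof}

\begin{proposition}\label{prop:log-coefficient}
If $\beta_\gamma(e)<\alpha(e)$, then almost surely
$\limsup_{r\to\infty}\mathsf d(r)/\log r\geq1/\gamma$.
\end{proposition}
\begin{proof}
Otherwise the upper limit is almost surely less than some $\kappa\in(0,1/\gamma)$.
Lemma~\ref{lem:stretch} then applies with $\psi(r)=\kappa\log(1+r)+C$, for a large
$C$. It gives
\[
 \PP(\mathsf d(m)\leq-\Lambda)\leq Cm\,\ee^{-\Lambda/\kappa}
 \quad\text{for }\Lambda>0.
\]
Since $\gamma<1/\kappa$, integration yields
$\EE[\ee^{-\gamma\mathsf d(m)}]\leq Cm$. Thus $\beta_\gamma(e)\geq\alpha(e)$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:poisson}\textup{(i)} and
\ref{thm:lattice}\textup{(i)}]
Take $\lambda=\lambda_e$ from Lemma~\ref{lem:ballistic}. In (P), every
$\beta_\gamma$ is invariant under rotations and is therefore curved at $e$. In both
cases, Theorem~\ref{thm:strict} gives $\beta_\gamma(e)<\alpha(e)$ for every
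$\gamma>0$. By Proposition~\ref{prop:log-coefficient} and \eqref{eq:delay-lower},
the upper limit in \eqref{eq:superlog} is almost surely at least
$1/(\gamma\lambda_e)$. Let $\gamma\downarrow0$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}\textup{(ii)}]
Let $\lambda_0>H(0)$ maximize $\bar\alpha_\lambda(e_0)/\lambda$, and put
$\gamma=1/(2L\lambda_0)$. Write $\alpha^\varepsilon_\lambda$ and
$\beta^\varepsilon_{\lambda,\gamma}$ for the norms of the medium
$\varepsilon\omega^0$. The unit sphere of $\bar\alpha_{\lambda_0}$ has positive
curvatures. Hence some Euclidean ball, with center $x_*$, contains it and touches it
only at $v_0=e_0/\bar\alpha_{\lambda_0}(e_0)$. Let $v_\varepsilon$ be a point of the
unit ball of $\beta^\varepsilon_{\lambda_0,\gamma}$ that is farthest from $x_*$, and
put $e_\varepsilon=v_\varepsilon/|v_\varepsilon|$. By \eqref{eq:sandwich},
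$e_\varepsilon\to e_0$. The norm $\beta^\varepsilon_{\lambda_0,\gamma}$ is curved at
$e_\varepsilon$, so Theorem~\ref{thm:strict} gives
\begin{equation}\label{eq:strict-lattice}
 \beta^\varepsilon_{\lambda_0,\gamma}(e_\varepsilon)
 <\alpha^\varepsilon_{\lambda_0}(e_\varepsilon).
\end{equation}

Let $s_\varepsilon$ be a supergradient at $\lambda_0$ of the concave function
$\lambda\mapsto\alpha^\varepsilon_\lambda(e_\varepsilon)$. By \eqref{eq:sandwich},
these functions converge near $\lambda_0$ to the smooth function
$\bar\alpha_\lambda(e_0)$. Its derivative at $\lambda_0$ is
$\bar\alpha_{\lambda_0}(e_0)/\lambda_0$, so $s_\varepsilon$ converges to this
number. Therefore
\[
 m_\varepsilon:=\alpha^\varepsilon_{\lambda_0}(e_\varepsilon)/s_\varepsilon-\lambda_0
 \to0.
\]
The medium $m_\varepsilon+\varepsilon\omega^0$ at parameter $\lambda$ has the same
potential as the medium $\varepsilon\omega^0$ at parameter $\lambda-m_\varepsilon$.
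By concavity,
$\alpha^\varepsilon_{\lambda-m_\varepsilon}(e_\varepsilon)\leq s_\varepsilon\lambda$,
with equality at $\lambda=\lambda_0+m_\varepsilon$. Thus this value attains the
maximum in \eqref{eq:speed} for the shifted medium. By \eqref{eq:strict-lattice},
Proposition~\ref{prop:log-coefficient} and \eqref{eq:delay-lower}, almost surely
\[
 \limsup_{r\to\infty}\frac{\mathcal D_{\theta,e_\varepsilon}(r)}{\log r}
 \geq\frac1{\gamma(\lambda_0+m_\varepsilon)}\geq L
\]
for all small $\varepsilon$.
\end{proof}

\subsection{A polynomial delay in the plane}

The proof below combines Lemma~\ref{lem:stretch} with the confinement strategy of
\cite{NP,Wuthrich}.

\begin{proof}[Proof of Theorem~\ref{thm:poisson}\textup{(ii)}]
Take $\lambda=\lambda_e$, and write $\alpha(x)=\alpha_0|x|$. Suppose that
$\limsup\mathsf d(r)/r^{1/6}<\varepsilon$ almost surely. By
\eqref{eq:delay-lower}, it suffices to reach a contradiction for some
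$\varepsilon>0$. Below, $c$ and $C$ do not depend on $\varepsilon$.
Lemma~\ref{lem:stretch} applies with $\psi(r)=\varepsilon r^{1/6}+C_\varepsilon$. By
invariance under rotations and translations,
\begin{equation}\label{eq:polynomial-tail}
 \PP\bigl(D(x,y)\leq\alpha_0|x-y|-\Lambda\bigr)
 \leq C\varepsilon^6|x-y|\Lambda^{-6}
 \quad\text{for }|x-y|\geq1,\ \Lambda\geq\Lambda_\varepsilon.
\end{equation}
Use the notation of Section~\ref{sec:planting} with $p=\alpha_0e$. With probability
tending to one,
\begin{equation}\label{eq:typical-weight}
 D(0,x_N)\leq\alpha_0|x_N|+C\varepsilon N^{1/6}.
\end{equation}

Consider the rectangle
$\mathcal T=\{x:|x\cdot e|\leq AN,\ |x_\perp|\leq N^{2/3}\}$. For a large constant
$A$, \eqref{eq:exit} shows that typically the path does not leave $\mathcal T$
through a short side before $\tau_{x_N}$. Cover the long sides by at most $CN$ balls
$B(y)$ centered on them. Each center satisfies
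\[
 \alpha_0(|y|+|x_N-y|)\geq\alpha_0|x_N|+3c_3N^{1/3}
\]
for some $c_3>0$. Apply \eqref{eq:polynomial-tail} with $\Lambda=c_3N^{1/3}$ to all
the pairs $(0,y)$ and $(y,x_N)$. Outside an event of probability $C\varepsilon^6$,
the paths that leave through a long side have total weight at most
\[
 C\sum_yG(0,y)G(y,x_N)\leq CN\ee^{-\alpha_0|x_N|-c_3N^{1/3}}.
\]
Compare this with \eqref{eq:typical-weight}, and use Lemma~\ref{lem:useful}. With
probability at least $1-C\varepsilon^6-o(1)$, the measure $\mu_N$ gives mass
$1-o(1)$ to the paths that stay in $\mathcal T$ and have $|\Pi|\geq N/2$.

At most $CN^{5/3}$ cubes meet $\mathcal T$. Form $S$ by selecting each of them
independently with probability $t=N^{-5/6}$. For any of the paths just described,
$|S\cap\Pi|$ is binomial with mean at least $N^{1/6}/2$. Thus it is at least
$N^{1/6}/4$ with probability $1-o(1)$. Let $\varepsilon$ be small and $N$ large. By
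Fubini's theorem and Markov's inequality, with probability at least $1/2$ we have
both \eqref{eq:typical-weight} and $\mu_N(|S\cap\Pi|\geq N^{1/6}/4)\geq1/2$. In that
case, Lemma~\ref{lem:gain} shows that $\omega^S$ belongs to the event
\[
 E=\bigl\{D(0,x_N)\leq\alpha_0|x_N|-\tfrac18\log(1+c_1)N^{1/6}\bigr\}.
\]
The law of $\omega^S$ has a density $W$ with respect to that of $\omega$, and
$\EE[W^2]\leq(1+t^2\mathsf v)^{CN^{5/3}}\leq C$. Hence
$1/4\leq\EE[W\1_E]^2\leq C\,\PP(E)$. But \eqref{eq:polynomial-tail} gives
$\PP(E)\leq C\varepsilon^6$. This is a contradiction when $\varepsilon$ is small.
\end{proof}

\subsection{Further discussion}

\begin{remark}
Our bounds concern upper limits. We do not prove that the delay is
superlogarithmic at every large distance, and in dimension three we obtain no rate
beyond $\log r$. The exponent $1/6$ is not expected to be optimal, since the
Kardar--Parisi--Zhang prediction in the plane is $1/3$. We have also left aside
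strongly contrasted media for which the maximum in \eqref{eq:speed} is not attained.
\end{remark}

\begin{remark}
On $\Z^3$, the proof gives \eqref{eq:superlog} for every weakly disordered medium
and every direction $e$ at which the norms $\beta_{\lambda_e,\gamma}$ are curved for
a sequence $\gamma\downarrow0$. We cannot verify this for a prescribed medium. This
is why Theorem~\ref{thm:lattice}(ii) adjusts the mean of the perturbation and the
direction.
\end{remark}

\begin{remark}
For $d\geq4$, transverse displacements of order $\sqrt{m\log m}$ lead to the
convergent series $\sum_m(m\log m)^{-(d-1)/2}$ in place of $R_M$, and the argument
gives no contradiction. This agrees with the equality of the quenched and annealed
norms at weak disorder in \cite{Flury,Zygouras09}.
\end{remark}

\end{document}
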